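\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,array}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fA}{\mathfrak A}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\BW}{\mathrm{BW}}
\newcommand{\gen}[1]{\langle#1\rangle}

\begin{document}

\title[Finite Symplectic Groups in Characteristic Two]
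{Finite Symplectic Automorphism Groups of K3 Surfaces in Characteristic Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite groups that act faithfully and symplectically on a K3 surface over an algebraically closed field of characteristic two, with no restriction on the height or the Artin invariant. They are the subgroups of eleven maximal groups. Only two of the eleven act on the surface of Artin invariant one, and we realize the other nine by explicit equations.
\end{abstract}
\maketitle

\section{Introduction}

By Mukai's theorem, the finite symplectic groups of complex K3 surfaces are the subgroups of eleven explicit groups \cite{Muk88}. In characteristic $p$ the groups of order prime to $p$ were determined in \cite{DK09,OS24}. Groups of order divisible by $p$ occur only for $p\leq11$. They have been classified for $p=11$ \cite{DK09J,OS24}, for $p=7$ \cite{WZ26} and for $p=5$ \cite{C5}, and general bounds for odd $p$ are given in \cite{WZ24}. For $p=2$, the only classification we know of concerns a single surface, the supersingular one of Artin invariant $1$ \cite{DK03,OS24}.

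This paper settles the case $p=2$. Here every automorphism of $2$-power order is symplectic, so all finite $2$-groups of automorphisms are part of the problem.

We use the group notation of \cite{Atlas}. The dihedral group of order $2n$ is $D_{2n}$, and $\fA_{m,n}=(\fS_m\times\fS_n)\cap\fA_{m+n}$. Put
\[
\Gamma_1=L_3(4).2_1,\qquad \Gamma_2=\Aut(\fS_6),\qquad \Gamma_3=2^{1+8}_+{:}\fA_5 .
\]
The group $\Gamma_1$ extends $L_3(4)$ by a unitary polarity. The group $\Gamma_3$ is defined in Appendix \ref{app} by its action on the surface $z^2+z=x^4y+xy^4$.

\begin{theorem}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $2$. A finite group acts faithfully and symplectically on some K3 surface over $k$ if and only if it is isomorphic to a subgroup of one of the following groups:
\[
\begin{array}{l|r@{\qquad\quad}l|r}
\text{group}&\text{order}&\text{group}&\text{order}\\\hline
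\Gamma_1&40320&\fS_3\times\fS_4&144\\
\Gamma_2&1440&2\times\fA_{4,3}&144\\
\Gamma_3&30720&Q_8\times D_{10}&80\\
2\times\fS_5&240&2\times\fS_3\times\fS_3&72\\
2^2\times\fS_4&96&Q_8\times\fS_3&48\\
&&2\times F_{21}&42.
\end{array}
\]
None of these eleven groups embeds in another.
\end{theorem}

The groups $\Gamma_1$ and $\Gamma_2$ are the two maximal groups found by Ohashi--Sch\"utt in Artin invariant $1$ \cite[Theorem 1.2]{OS24}. The upper bound in Theorem \ref{thm:main} is proved in the following more precise form.

\begin{proposition}\label{prop:refined}
Let $X$ be a K3 surface over $k$ and let $G$ be a finite group of symplectic automorphisms of $X$.
\begin{enumerate}
\item If $X$ is supersingular, then $G$ embeds in one of the five groups in the left column.
\item If $X$ has finite height, then $G$ embeds in one of the eleven groups, and its Sylow $2$-subgroups have order at most $16$.
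\end{enumerate}
\end{proposition}

Thus the six groups in the right column act only in finite height, while $\Gamma_3$ and $2^2\times\fS_4$ act only on supersingular surfaces of Artin invariant at least $2$. We do not determine the groups on each separate stratum.

\begin{corollary}
In characteristic $2$, a finite symplectic group of a K3 surface has order at most $40320$, and a finite $2$-group of automorphisms has order at most $2^{11}$. Both bounds are attained. The nonabelian finite simple groups acting on K3 surfaces are $\fA_5$, $L_2(7)$, $\fA_6$ and $L_3(4)$.
\end{corollary}

The two parts of Proposition \ref{prop:refined} need different methods. In finite height we let $G$ act on the formal Brauer group. The kernel is one of Mukai's groups, restricted by a lattice bound like the one in \cite{WZ24,WZ26}. The extensions are then controlled by the Lefschetz formula.

For supersingular surfaces we pass to overlattices of the N\'eron--Severi lattice and study the roots that appear. This idea comes from the root pairs of Wang--Zheng \cite{WZ24}. In characteristic $2$, each overlattice of index two contributes an orthogonal frame of roots. Either the abstract group descends to a smaller Artin invariant, or it contains a nontrivial sign change of every one of these frames. The second alternative is very rigid. It leads to the Barnes--Wall lattice, and hence to $\Gamma_3$, or to one of a few smaller configurations.

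The surfaces are constructed in Appendix \ref{app}. Apart from the published tables \cite{Atlas,HM16} and the results quoted from them, no machine computation is used.

\section{Supersingular K3 Lattices and Frames}\label{sec:frames}

For a lattice $L$, let $A_L=L^\vee/L$, and let $\ell(L)$ and $\ell_p(L)$ be the minimal numbers of generators of $A_L$ and of its $p$-part. Root lattices are written in boldface. We use the gluing theory of \cite{Nik79} freely.

In this section and in Section \ref{sec:ss} we reverse the sign of the intersection form, so that roots have norm $2$. The N\'eron--Severi lattice in Artin invariant $\sigma$ is then the unique even lattice $N=N_\sigma$ of signature $(21,1)$ such that $A=A_N\cong(\BZ/2)^{2\sigma}$ and all vectors of $N^\vee$ have integral norm \cite[\S1]{RS81}. The norm modulo $2$ makes $A$ a quadratic space over $\BF_2$, of minus type because of the signature. A nonzero class is \emph{singular} or \emph{nonsingular} according as its norm is even or odd. Two classes are \emph{linked} if their product is $\frac12$ modulo $\BZ$. A class is \emph{represented in} a subspace of $N\otimes\BQ$ if it contains a vector of that subspace.

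For a finite group $H\leq O(N)$, let $V_H$ be the orthogonal complement of the fixed space in $N\otimes\BQ$, and put $S_H=N\cap V_H$. The \emph{rank} of an element $g$ is $\dim V_g$, and $\pi_g$ is the projection onto $V_g$. A finite group $G\leq O(N)$ is \emph{admissible} if it acts trivially on $A$ and $S_G$ is positive definite without roots. In that case $\dim V_G\leq21$ and
\begin{equation}\label{eq:basic}
gu-u\in S_G\qquad(g\in G,\ u\in N^\vee).
\end{equation}
Subgroups of admissible groups are admissible. We call an abstract group \emph{superspecial} if it embeds in $\Gamma_1$ or $\Gamma_2$.

\begin{lemma}\label{lem:geometry}
A finite symplectic group of a supersingular K3 surface of Artin invariant $\sigma$ is admissible on $N_\sigma$. A group admissible on $N_1$ is superspecial.
\end{lemma}

\begin{proof}
Automorphisms act faithfully on the N\'eron--Severi lattice \cite[\S8]{RS81}. They are symplectic exactly when they act trivially on $A$ \cite[\S3]{OS24}. A finite group fixes an ample class, which proves the first statement.

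Let $X_1$ be the surface of Artin invariant $1$, and let $O'$ be the group of isometries preserving its ample cone. By the description in \cite[\S5.3]{DK03}, $\Aut(X_1)$ has index two in $O'$. Its image in $O(A)\cong\fS_3$ has odd order, whereas the reflection in a dual vector of norm $1$ induces a transposition. Hence $\Aut(X_1)$ contains the kernel of $O'\to O(A)$. An admissible group preserves a Weyl chamber, so it is conjugate to a symplectic group of $X_1$. Now apply \cite[Theorem 1.2]{OS24}.
\end{proof}

\begin{lemma}\label{lem:small}
Let $G$ be admissible, and let $g\in G$ have prime order and rank at most $13$. Then one of the following holds:
\begin{enumerate}
\item $g^2=1$ and $S_g\cong\mathbf E_8(2)$;
\item $g^2=1$ and $\rk S_g=\ell_2(S_g)=12$;
\item $g^3=1$, $\rk S_g=12$ and $\ell_3(S_g)=6$.
\end{enumerate}
In particular, $G$ acts faithfully on every $G$-stable subspace of $V_G$ of dimension at least $14$.
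\end{lemma}

\begin{proof}
Let $p$ be the order of $g$. It acts trivially on $A_{S_g}$, so $S_g$ is $p$-elementary and $\ell(S_g)\leq\rk S_g/(p-1)$ \cite[Lemma 2.3]{WZ26}. If $p=2$, the rank and the length have the same parity. They cannot both be $13$, since a definite unimodular lattice of rank $13$ represents $1$. Hence $\rk S_g+\ell(S_g)\leq24$. Under this condition $S_g$ is the coinvariant lattice of an isometry of the Leech lattice \cite{GHV12,MM25,Zhe25}. The three cases are nos.~2, 5 and 4 of \cite[Table 1]{HM16}.
\end{proof}

We record two consequences. First, if $g$ has rank $8$, then $S_g^\vee=\frac12S_g\cong\mathbf E_8(\frac12)$. Each nonsingular class of $A_{S_g}$ contains a vector of norm $1$, and each singular class contains eight orthogonal pairs $\pm v$ of norm $2$. Second, let $P\leq G$ be elementary abelian with all involutions of rank $8$. Then
\begin{equation}\label{eq:mult}
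\text{every nontrivial character of $P$ has multiplicity $16/|P|$ in $V_P$.}
\end{equation}

Let $G$ be admissible and $a\in A$ singular. The \emph{frame} $F_a$ is the set of vectors of norm $2$ in $V_G$ that lie in the class $a$. For $v,v'\in F_a$ we have $v\pm v'\in S_G$, so either $v'=\pm v$ or $v'\perp v$. Thus $F_a$ is a $G$-stable set of orthogonal pairs. Its reflections generate the group $W(F_a)$ of sign changes. Put
\[
E_a=G\cap W(F_a).
\]
This is a normal elementary abelian $2$-subgroup of $G$.

\begin{lemma}\label{lem:descent}
Let $Y\subset A$ be totally singular, and let $R$ be the union of the frames $F_a$ for $0\neq a\in Y$. Then $G/(G\cap W(R))$ is isomorphic to an admissible group on $N_{\sigma-\dim Y}$.
\end{lemma}

\begin{proof}
The overlattice $N'$ defined by $Y$ is isomorphic to $N_{\sigma-\dim Y}$, and $R$ is the set of its roots in $V_G$. The group $W(R)G$ acts trivially on $A_{N'}$. The stabilizer $G'$ of a positive system of $R$ is a complement to $W(R)$ in this group. We have $V_{G'}\subset V_G$, and $V_{G'}$ is orthogonal to the Weyl vector of $R$. Hence $G'$ is admissible.
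\end{proof}

Let $M_{20}=2^4{:}\SL_2(4)$ be the stabilizer of a point in $L_3(4)$.

\begin{lemma}\label{lem:groups}
Let $H$ be superspecial.
\begin{enumerate}
\item If $H$ has a central four-group, or two distinct noncentral minimal normal $2$-subgroups, then $H$ embeds in $M_{20}$.
\item If $H=2\times H_0$ with $|H_0|=3\cdot2^n$, then $H_0$ embeds in $\fS_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Atlas}, the centralizer in $\Gamma_1$ of an inner involution is a $2$-group, and that of an outer involution is $2\times3^2{:}Q_8$. The involution centralizers in $\Gamma_2$ are $2\times\fS_4$, $2\times F_{20}$ and a group of order $32$. This gives (2).

A four-group in $L_3(4)$ consists of elations with a common centre or a common axis. An outer element of $\Gamma_1$ exchanges centres and axes, and acts semilinearly on any root group that it normalizes. So it centralizes no such four-group, and the centralizer is a $2$-subgroup of $L_3(4)$. The centralizer of any other four-group of $\Gamma_1$ or $\Gamma_2$ embeds in $2\times Q_8$ or $2\times D_8$. Both are subgroups of $M_{20}$.

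Two noncentral minimal normal $2$-subgroups generate an elementary abelian group of order at least $16$. Such a group is the unipotent radical of a maximal parabolic subgroup of $L_3(4)$, and its normalizer in $\Gamma_1$ is isomorphic to $M_{20}$.
\end{proof}

\section{Finite Symplectic Groups on Finite-Height K3 Surfaces}\label{sec:finite}

Let $X$ have finite height $h$ and Picard number $\rho$, and let $G$ be a finite symplectic group of $X$. After specialization we may assume that $k=\overline{\BF}_2$. The action on $H^2(X,\BQ_\ell)$ is faithful \cite{Keu16}. Let $T$ be the transcendental part of this space, so that $\dim T=22-\rho\geq2h$.

Crystalline cohomology splits by slopes as $H_{<1}\oplus H_1\oplus H_{>1}$, and $H_{<1}$ is the Dieudonn\'e module of the formal Brauer group. The summand $H_1$ is obtained by extension of scalars from a unimodular $\BZ_2$-lattice $\Lambda$ of rank $22-2h$. This lattice contains $\NS(X)\otimes\BZ_2$ as a primitive sublattice \cite[II.5, II.7]{Ill79}.

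Let $Q$ be the image of $G$ in the automorphism group of the formal Brauer group, and let $G_0$ be the kernel.

\begin{lemma}\label{lem:Q}
The group $Q$ is a cyclic $2$-group or $Q_8$. If it has an element of order $2^j$, then $2^{j-1}$ divides $h$. The group $G_0$ acts trivially on $T$, and no nontrivial element of $Q$ fixes a nonzero vector of $T$.
\end{lemma}

\begin{proof}
The group $Q$ lies in a central division algebra of degree $h$ over $\BQ_2$. It is trivial on the tangent space $H^2(X,\mathcal O_X)$, so it is a $2$-group. It is therefore cyclic or generalized quaternion. It cannot contain $Q_{16}$, because the faithful component of $\BQ_2[Q_{16}]$ is $M_2(\BQ_2(\sqrt2))$. The degree of a subfield divides $h$.

Let $e\in\BQ[G]$ be a central idempotent that kills $H_{<1}\otimes\BQ$. By duality it kills $H_{>1}\otimes\BQ$. The characteristic polynomial of Frobenius on $eH^2(1)$ is rational and independent of the cohomology theory \cite{KM74}. Its roots are units at every prime and have absolute value one, so they are roots of unity. The Tate conjecture \cite{KMP16,IIK21} gives $eT=0$. Hence every irreducible constituent of $T$ is conjugate to a constituent of $H_{<1}$, and the last assertion follows.
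\end{proof}

Let $S\subset\NS(X)$ be the coinvariant lattice of $G_0$ and let $c$ be its rank. It is also the coinvariant lattice of $G_0$ in $\Lambda$ and in $H^2(X,\BZ_\ell)$. So $G_0$ acts trivially on $A_S$, and
\begin{equation}\label{eq:bound}
c+\ell_2(S)\leq22-2h,\qquad c\leq21-2h.
\end{equation}
The surface $X$ lifts to characteristic zero with the same Picard group and ample cone, and automorphisms of the lift specialize injectively \cite[\S\S2, 4]{LM18}. By the complex Torelli theorem, the full group of isometries of $S$ trivial on $A_S$ acts symplectically on the lift, and hence on $X$. It is normalized by $G$. After enlarging $G$, we may therefore assume that $G_0$ is this group.

These groups and their lattices are listed in \cite[Table 10.2]{Has12}. They are also the entries of \cite[Table 1]{HM16} with fixed rank at least $5$ and $\alpha\geq2$. Condition \eqref{eq:bound} leaves
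\begin{gather*}
1,\ 2,\ 3,\ 2^2,\ 4,\ \fS_3,\ D_8,\ D_{10},\ D_{12},\ \fA_4,\ \fA_{3,3},\ F_{20},\ F_{21},\ \fS_4,\\
3^2{:}4,\ \fS_3\times\fS_3,\ \fA_5,\ \fA_{4,3},\ N_{72}=\fS_3\wr2,\ \fS_5,\ L_2(7),\ \fA_6 .
\end{gather*}
For $h\geq2$ only $1,2,3,\fS_3,D_{10},\fA_{3,3}$ remain, and for $h\geq4$ only $1$ and $3$. The character of $G_0$ on $H^*(X,\BQ_\ell)$ is Mukai's character.

A symplectic automorphism $\tau$ of order $3$ or $7$ has $6$ or $3$ reduced fixed points \cite[Theorem 3.3]{DK09}. If $z$ is a $2$-element commuting with $\tau$, then $\tau$ is a power of $z\tau$. The Lefschetz formula therefore gives
\begin{equation}\label{eq:lef}
\Tr(z\tau\mid H^*(X,\BQ_\ell))=\#\Fix(\tau)^z.
\end{equation}
The groups $3^2$ and $F_{21}$ do not embed in $\SL_2(k)$, so they have no fixed point. If $\tau$ lies in one of them and generates a normal subgroup, then all orbits of that group on $\Fix(\tau)$ have length three.

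\begin{proposition}\label{prop:Qsmall}
If $|Q|\leq2$, then $G$ embeds in a group of Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
Each $G_0$ in the list embeds in $\Gamma_1$, $\Gamma_2$ or $\fS_3\times\fS_4$, so let $|Q|=2$.

If $G_0$ is a $2$-group, then $|G|\leq8$ or $G$ is one of $D_{16}$, $\mathrm{SD}_{16}$, $2\times D_8$, $4\circ D_8$. All these groups embed in $\Gamma_2$ or $2^{1+8}_+$. If $G_0$ is $3$ or $D_{12}$, then $G$ embeds in $\fS_3\times D_8$ or $\fS_3\times2^2$, and so in $\fS_3\times\fS_4$.

Otherwise $G_0$ has trivial centre. Then $G$ is $2\times G_0$, or the preimage in $\Aut(G_0)$ of a subgroup of order two of $\Out(G_0)$. For $\fS_3$, $D_{10}$, $F_{20}$, $\fA_4$, $\fS_4$, $\fA_5$ and $\fS_5$, all such groups lie in $2\times\fS_5$. The other cases are as follows, apart from $N_{72}$.
\[
\begin{array}{c|l|l}
G_0&2\times G_0\text{ lies in}&\text{other extensions}\\\hline
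F_{21}&2\times F_{21}&7{:}6\leq\PGL_2(7)\leq\Gamma_1\\
\fA_{3,3}&2\times\fS_3\times\fS_3&\fS_3\times\fS_3,\ 3^2{:}4\leq\Gamma_2\\
3^2{:}4&2\times3^2{:}Q_8\leq\Gamma_1&\text{subgroups of }3^2{:}\mathrm{SD}_{16}\leq\Gamma_2\\
\fS_3\times\fS_3&2\times\fS_3\times\fS_3&N_{72}\leq\Gamma_2\\
\fA_{4,3}&2\times\fA_{4,3}&\fS_3\times\fS_4\\
L_2(7)&\text{excluded below}&\PGL_2(7)\leq\Gamma_1\\
\fA_6&\text{excluded below}&\text{subgroups of }\Gamma_2
\end{array}
\]

Suppose that $G_0$ is $N_{72}$, $L_2(7)$ or $\fA_6$. Then $c=19$, and $|A_S|$ is $324$, $196$ or $180$. Hence $h=1$, $\rho=20$, and $\NS(X)^{G_0}=\BZ l$. The number $d=|\det\NS(X)|$ is odd, because $\NS(X)\otimes\BZ_2=\Lambda$. Frobenius is a rotation of the plane $T$, so its eigenvalues generate $\BQ(\sqrt{-d})$. Their slopes are distinct, so $2$ splits in this field and $d\equiv7\pmod8$.

For odd $p$, the involution of $Q$ splits $H^2(X,\BZ_p)^{G_0}$ into $\BZ_pl$ and the transcendental lattice. Thus $d\cdot l^2$ and $|A_S|$ have the same odd part. This excludes $N_{72}$. For $L_2(7)$ it forces $d=7$ and $7\mid l^2$. For $\fA_6$ it forces $d=15$ and $3\mid l^2$.

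Now assume $G=\gen z\times G_0$. For $L_2(7)$, the character of $S$ is $2\chi_6+\chi_7$. Take $\tau$ of order $7$, and let $s$ be the trace of $z$ on the multiplicity space of $\chi_6$. The involution $z$ commutes with $F_{21}$, so it fixes $\Fix(\tau)$ pointwise. By \eqref{eq:lef} we get $1-s=3$. Hence $z=-1$ on $2\chi_6$.

For $\fA_6$, the character of $S$ is $\chi_5+\chi_5'+\chi_9$. Let $z$ act on the first two summands by signs $\alpha$ and $\beta$, and take a $3$-cycle $\tau$. As $z$ commutes with $3^2$, it fixes none or all of $\Fix(\tau)$. So $1+2\alpha-\beta\in\{0,6\}$, which gives $\alpha=\beta=-1$.

In both cases, with $p=7$ or $3$ respectively, the unimodular lattice $H^2(X,\BZ_p)^z$ involves only $l$ and possibly a character of $p$-defect zero. The latter splits off as an orthogonal summand. Hence $p\nmid l^2$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:Qlarge}
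If $|Q|\geq4$, then $G$ embeds in a group of Theorem \ref{thm:main}. Moreover $|Q|\leq8$ and $4\nmid|G_0|$.
\end{proposition}

\begin{proof}
Here $h$ is even, so $4\nmid|G_0|$. The central involution of $Q$ is a square and acts as $-1$ on $T$. Whenever $\NS(X)^{G_0}$ has rank two, this involution acts trivially on it, since $Q$ fixes an ample class.

Suppose $Q=C_{16}$. Then $h=8$, $G_0=1$, $\dim T=16$ and $\rho=6$. The involution is trivial on $\NS(X)$, so $\NS(X)$ is unimodular at odd primes. It is unimodular at $2$ as well, since $\NS(X)\otimes\BZ_2=\Lambda$. There is no even unimodular lattice of signature $(1,5)$, so this case is impossible.

Suppose $Q=C_8$ and $G_0=\gen\tau$ has order three. Then $h=4$, $\dim T=8$ and $\rk\NS(X)^\tau=2$. The involution $z\in G$ is the fourth power of an element permuting $\Fix(\tau)$, so it fixes all six points. But $z$ has trace $-4$ on the $\tau$-invariant cohomology, and $z\tau$ has trace at most $6$ on $S$. This contradicts \eqref{eq:lef}. So $Q=C_8$ gives only $G=C_8\leq\Gamma_2$.

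It remains to treat $Q=C_4$ and $Q=Q_8$. If $G_0$ is $1$, $3$ or $\fS_3$, then $G\leq Q_8\times\fS_3$. If $G_0=2$, then $G$ is $8$, $2\times4$, $2\times Q_8$ or $4{:}4$. The last group embeds in $\Gamma_3$ by Lemma \ref{lem:sub}. In the two remaining cases $c=16$, so $\dim T=4$ and $K=\NS(X)^{G_0}$ has rank two.

Let $G_0=D_{10}$. For $Q=C_4$ we get $4\times D_{10}$ or $2\times F_{20}$. Let $Q=Q_8$. We have $A_S\cong(\BZ/5)^4$, so $K$ is unimodular away from $5$. Each Jordan constituent of the $5$-adic transcendental lattice gives an orthogonal representation of $Q_8$ on which the centre acts as $-1$. Its rank is therefore divisible by four. So this lattice accounts for all of $A_S$, and $K$ is the hyperbolic plane $U$.

Thus $\NS(X)=U\oplus S$. As $S$ has no roots, $U$ contains the fibre class and the section of an elliptic or quasi-elliptic fibration, and $G$ preserves both. An element $\tau$ of order $5$ does not fix the section pointwise, so it acts faithfully on the base. In $\PGL_2(k)$ it is conjugate to no power of itself except $\tau^{\pm1}$. Hence $Q\to\Out(D_{10})$ is trivial and $G=Q_8\times D_{10}$.

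Let $G_0=\fA_{3,3}$. The group $\Out(G_0)=\fS_4$ permutes the four subgroups $\gen{\tau_i}$ of order three. Suppose that an element of order four in $Q$ fixes one of them. Lift it to a $2$-element $g\in G$. Then $g$ acts on $3^2$ as $\pm1$ or as a reflection. So it normalizes at least two of the $\gen{\tau_i}$, and $z=g^2$ centralizes $3^2$. For these two indices $z$ preserves both orbits of $3^2$ on $\Fix(\tau_i)$, and so it fixes all six points.

On the other hand, $z$ has trace $0$ on the $3^2$-invariant cohomology. Let $s$ be its trace on $S$. Then
\[
\sum_{i=1}^4\Tr(z\tau_i)=s-\tfrac32s\leq8,
\]
while \eqref{eq:lef} makes this sum at least $12$. Therefore every element of order four in $Q$ permutes the four subgroups without fixed points. It follows that $G$ is $3^2{:}8\leq\Gamma_2$, or one of $2\times3^2{:}4$ and $2\times3^2{:}Q_8$, which lie in $\Gamma_1$.
\end{proof}

These two propositions prove Proposition \ref{prop:refined}(2).

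\section{Finite Symplectic Groups on Supersingular K3 Surfaces}\label{sec:ss}

\subsection{Reduced actions}

We call an admissible group $G$ \emph{reduced} if $\sigma\geq2$ and $E_a\neq1$ for every singular class $a$. By Lemmas \ref{lem:geometry} and \ref{lem:descent}, an admissible group is either superspecial or has a reduced action on some $N_\sigma$. Until Section \ref{ss:end}, $G$ is reduced.

Since $G$ preserves every frame, an involution $g\in G$ satisfies
\begin{equation}\label{eq:012}
(\pi_gw)^2\in\{0,1,2\}\qquad(w\in F_b).
\end{equation}

\begin{lemma}\label{lem:basic}
Let $a$ be a singular class.
\begin{enumerate}
\item The frame $F_a$ has at most $16$ pairs, and each $z\in E_a\setminus\{1\}$ has rank $8$ or $16$.
\item If $g\in G$ is an involution of rank $8$ and $a$ is represented in $V_g$, then $g\in E_a$.
\item Let $e\in N^\vee\cap V_G$ have norm $1$. Then $Ge=\{\pm e\}$. If the class of $e$ is linked to $a$, then $F_a$ has eight pairs and $E_a=\{1,z\}$, where $z$ is central and $ze=-e$.
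\end{enumerate}
\end{lemma}

\begin{proof}
Take a singular class $b$ linked to $a$, and $w\in F_b$. The products of $w$ with the vectors of $F_a$ are $\pm\frac12$ or $\pm\frac32$. Each pair thus contributes at least $\frac18$ to the norm of $w$. If $z$ negates $m$ pairs, then $(\pi_zw)^2\equiv m/8\pmod\BZ$. With \eqref{eq:012} this proves (1).

In (2), the class $a$ contains a singular class of $A_{S_g}$, and hence eight orthogonal pairs spanning $V_g$.

In (3), the vector $ge-e\in S_G$ has norm $0$ or $4$, so $ge=\pm e$. Each pair of $F_a$ contributes $\frac18$ to the norm of $e$. So there are exactly eight pairs, and $e$ lies in their span.
\end{proof}

Two linked singular classes $a,b$ are \emph{fused} if $a+b$ contains a vector $e\in V_G$ of norm $1$. Then $F_b$ is the reflection of $F_a$ in $e$, and $E_a=E_b$ has order two. Otherwise we call them \emph{unbiased}. In that case all products between $F_a$ and $F_b$ are $\pm\frac12$. An element $z\in E_a$ of rank $8$ then satisfies
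\begin{equation}\label{eq:unb}
(\pi_zw)^2=1,\quad\text{that is,}\quad zw\perp w\qquad(w\in F_b).
\end{equation}

\subsection{The Barnes--Wall case}

The Barnes--Wall lattice $\BW$ of rank $16$ arises by Construction B from the Reed--Muller code $RM(1,4)$. Its isometry group is $2^{1+8}_+.\Omega_8^+(2)$. This group acts on the plus-type space $A_\BW\cong\BF_2^8$ with kernel $2^{1+8}_+$ \cite[Chapter 4, \S10]{CS99}. The four-dimensional subspaces of minus type form one orbit. Let $\Gamma_3'$ be the pointwise stabilizer of one of them. It is an extension of $\Omega_4^-(2)=\fA_5$ by $2^{1+8}_+$.

\begin{proposition}\label{prop:BW}
If some $E_a$ contains an element $z$ of rank $16$, then $G$ embeds in $\Gamma_3'$.
\end{proposition}

\begin{proof}
Write $F_a=\{\pm v_1,\dots,\pm v_{16}\}$, $V=V_z$ and $K=N^z$. The element $z$ is central, and $G$ acts faithfully on $V$. If $b$ is singular and linked to $a$, every vector of $F_b$ has the form $\frac14\sum\pm v_i$. These classes and $a$ generate $A$. So every class is represented in $V$, and $A_{S_z}=A\oplus A_K(-1)$.

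Fix such a class $b$, and choose signs so that $w=\frac14\sum v_i\in F_b$. The lattice $S_z+\BZ v_1$ is an overlattice of $\bigoplus\BZ v_i$. It is given by a doubly even code $C$, and $S_z$ consists of its vectors having integral product with $w$. Hence
\[
F_b=\Bigl\{w-\tfrac12\sum_{i\in J}v_i : J\in C\Bigr\}.
\]
Since $F_b$ is a frame with at least eight pairs, $C$ has weights $0,8,16$ and dimension at least four. If $\dim C=5$, then $C=RM(1,4)$ and $S_z=\BW$. As $G$ fixes $A\subset A_\BW$ pointwise, we are done.

Otherwise $C$ is $RM(1,3)$ with each coordinate doubled, and $|A_{S_z}|=2^{10}$. All vectors of $S_z^\vee$ have integral norm. By \cite{Nik81}, $K$ is $U\oplus\mathbf D_4$ or $U(2)\oplus\mathbf D_4$. In particular $\sigma\geq3$.

The Dynkin diagram of $K$ is a star with centre $c$. For $U(2)\oplus\mathbf D_4$ it has five legs $l_1,\dots,l_5$ of length one. For $U\oplus\mathbf D_4$ it has three such legs $l_1,l_2,l_3$ and one leg of length two. These diagrams are hyperbolic, so they define Weyl chambers \cite[Proposition 5.10]{Kac90}. Thus $G$ acts on $K$ by permuting the $l_i$. The nonsingular classes of $A_K$ are the classes $\kappa_{ij}$ of the vectors $\frac12(l_i-l_j)$, which have norm $1$. No three of these classes are mutually orthogonal.

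We claim that every singular class $b'\in A$ has a vector of $F_{b'}$ in $V$. Let $w'\in F_{b'}\setminus V$. It is not orthogonal to $V$, since all of $A$ is represented in $V$. So $\frac12(w'+zw')\in K^\vee$ has norm $1$. Different orbits of $z$ on the pairs give orthogonal vectors, and these lie in different classes because $S_G$ has no roots. Hence at most four of the pairs of $F_{b'}$ lie outside $V$. This proves the claim.

The doubled coordinates $\{i,j\}$ give sixteen orthonormal vectors $\frac12(v_i\pm v_j)$ in $S_z^\vee$. They are all the vectors of norm $1$, up to sign. Their classes span a subspace $Y=Y^\perp$ of dimension five in $A_{S_z}$, and they are its sixteen nonsingular classes. Let $\mathfrak b$ be the coset of $Y$ formed by the classes linked to all sixteen. The reflections in the sixteen vectors preserve $S_z$ and are transitive on $\mathfrak b$. One class of $\mathfrak b$ comes from enlarging $C$ to $RM(1,4)$. So every class of $\mathfrak b$ has minimal norm $4$ and defines an overlattice isomorphic to $\BW$. By the claim, $\mathfrak b\cap A=\emptyset$.

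Put $Y_K=Y\cap A^\perp$, viewed inside $A_K$. If a class $\beta\in A_K$ is linked to exactly the nonsingular classes of $Y_K$, then $\alpha+\beta\in\mathfrak b$ for some $\alpha\in A$. Since $\beta=0$ is impossible, $Y_K$ contains a nonsingular class. If $\kappa_{ij}\in Y_K$, then $l_i$ and $l_j$ lie in different $G$-orbits. Otherwise $\frac12(l_i-l_j)$ and one of the sixteen vectors would add up to a root of $S_G$. After relabelling there are two cases.
\begin{itemize}
\item The only nonsingular class of $Y_K$ is $\kappa_{12}$. Then $G$ fixes $l_1$ and $l_2$. Take $\beta=\kappa_{13}$ if there are three short legs, and $\beta=\frac12(2c+l_2+\dots+l_5)$ if there are five.
\item The nonsingular classes are $\kappa_{12}$ and $\kappa_{34}$. Then $G$ acts on the legs through a subgroup of $\gen{(13)(24)}$. Take $\beta=\kappa_{13}$.
\end{itemize}
In each case $\beta$ is fixed by $G$, so we obtain a $G$-fixed class $b_0\in\mathfrak b$. Thus $G$ preserves an overlattice $\BW$, and fixes the image of $A\cap b_0^\perp$ in $A_\BW$ pointwise. As $\sigma\geq3$, this image contains a four-dimensional subspace of minus type.
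\end{proof}

\subsection{Triples of involutions}

From now until Section \ref{ss:end}, all nontrivial elements of all $E_a$ have rank $8$. Let $a$ and $b$ be unbiased. By \eqref{eq:unb} we have $E_a\cap E_b=1$, so these normal subgroups commute. For nontrivial $z\in E_a$ and $z'\in E_b$, the same formula gives
\[
\dim(V_z\cap V_{z'})=\Tr(\pi_z\pi_{z'})=4.
\]
Hence $zz'$ has rank $8$.

A \emph{pentad} consists of five mutually linked singular classes $a_1,\dots,a_5$ with sum zero. Equivalently, it is the set of singular classes of a four-dimensional subspace $B\subset A$ of minus type.

Given mutually unbiased classes $a_i$, write $E_i=E_{a_i}$. For a chosen $z_i\in E_i\setminus\{1\}$, write $V_i=V_{z_i}$ and $I_i=F_{a_i}\cap V_i$. Put
\[
t(z_1,z_2,z_3)=\dim(V_1\cap V_2\cap V_3).
\]
The product $z_1z_2z_3$ has rank $4t$, so $t\in\{0,2,3,4\}$ by Lemma \ref{lem:small}. The trace of $z_2z_3$ on $V_1$ is $4t-8$.

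We shall use coordinates with respect to a set $\Omega$ of orthogonal vectors of norm $\frac12$, called \emph{points}. Four points form a \emph{tetrad} of $I_i$ if four pairs of $I_i$ have the form $\pm p_1\pm p_2\pm p_3\pm p_4$. Differences of these vectors show that $2p_r\pm2p_s\in S_G$. If the tetrads connect $\Omega$, then $S_G$ contains all vectors $\sum2n_pp$ with $\sum n_p$ even. Reducing modulo these vectors, and using that $S_G$ has no roots, we obtain two facts.
\begin{enumerate}
\item[(a)] The coordinates of a vector of $N^\vee$ along $\Omega$ lie all in $\BZ$ or all in $\BZ+\frac12$.
\item[(b)] Let $x\in S_G$ be an integral combination of points. The number of odd coordinates of $x$ is zero or at least eight. If it is zero, the sum of the coordinates is divisible by four.
\end{enumerate}

\begin{lemma}\label{lem:not3}
If the classes of a pentad are mutually unbiased, then $t(z_1,z_2,z_3)\neq3$ for all choices of $z_i\in E_i\setminus\{1\}$.
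\end{lemma}

\begin{proof}
Suppose $t=3$, and let $\{i,j,k\}=\{1,2,3\}$. The element $z_jz_k$ has trace $4$ on $V_i$, whereas nontrivial elements of $E_i$ have trace $0$ or $-8$ there. By Lemma \ref{lem:basic}(2), it negates no vector of $I_i$. So $\gen{z_j,z_k}$ has one orbit of four pairs and two orbits of two pairs on $I_i$.

The long orbit gives a tetrad $T_i=\{\epsilon_i,\eta_{ij},\eta_{ik},\mu_i\}$. Here $\epsilon_i\in V_1\cap V_2\cap V_3$, the point $\eta_{ij}$ spans $V_i\cap V_j\cap V_k^\perp$, and $\mu_i\in V_i\cap V_j^\perp\cap V_k^\perp$. A vector of a short orbit is $x+y$, where $x\in V_1\cap V_2\cap V_3$ and $y\in V_i\cap V_j^\perp\cap V_k^\perp$ have norm $1$. Pairing it with the long orbit of $I_j$ gives $(x,\epsilon_j)=\pm\frac12$. It follows that the $\epsilon$'s are mutually orthogonal and that $x=\pm\epsilon_j\pm\epsilon_k$. So the short orbits form a second tetrad $T_i'=\{\epsilon_j,\epsilon_k,\mu_i',\mu_i''\}$. We have obtained fifteen points.

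Choose $z_4$ and $z_5$, and let $w\in I_4$. The involution $z_4$ is diagonal on $T_1$ and does not negate all of it, by \eqref{eq:unb}. Hence $w$ has a zero coordinate, and its coordinates are integers by (a). By \eqref{eq:unb}, the support of $w$ meets each of the six tetrads once. Since $w$ has norm $2$, its orbit under $\gen{z_1,z_2,z_3}$ gives a tetrad of one of the types
\[
\alpha_i=\{\epsilon_i,\mu_i^*,\eta_{jk},o\},\qquad
\beta_i=\{\epsilon_i,\mu_i^*,\mu_j,\mu_k\}.
\]
Here $\mu_i^*\in\{\mu_i',\mu_i''\}$, and $o$ is orthogonal to the fifteen points. The two tetrads of $I_4$ are orthogonal, so they have different indices $i$. The same holds for $I_5$.

A tetrad of $I_4$ and a tetrad of $I_5$ share exactly one point. Indeed, all products between their vectors are $\pm\frac12$, so the product of the projections onto their spans has trace $1$. Some index, say $1$, occurs in both $I_4$ and $I_5$. The two tetrads of index $1$ then have different types, say $\alpha_1$ for $I_4$ and $\beta_1$ for $I_5$. Types $\alpha_i$ and $\beta_j$ are disjoint for $i\neq j$. Hence the second tetrads have types $\beta_j$ for $I_4$ and $\alpha_j$ for $I_5$, with a common index, say $j=2$. Moreover $\alpha_1$ and $\alpha_2$ share the point $o$.

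Add five vectors, one from each $I_i$, supported on $T_1'$, $T_2'$, $T_3$, $\alpha_1$ and $\alpha_2$. The sum lies in $S_G$, because $\sum a_i=0$. Its odd coordinates are at $\epsilon_3$, at $\mu_3$, at one of $\mu_1',\mu_1''$ and at one of $\mu_2',\mu_2''$. This contradicts (b).
\end{proof}

We call a triple $z_1,z_2,z_3$ for mutually unbiased classes \emph{good} if the $z_i$ are central, $t=2$, and $z_jz_k\notin E_i$ whenever $\{i,j,k\}=\{1,2,3\}$. By \eqref{eq:mult}, the space $V=V_1+V_2+V_3$ is then a sum of seven $G$-stable planes. The action of $G$ on $V$ is faithful.

\begin{lemma}\label{lem:good}
Let $z_1,z_2,z_3$ be a good triple.
\begin{enumerate}
\item The space $V$ has a basis of fourteen points, two in each plane, and each $I_i$ has two tetrads $T_i,T_i'$. The subgroup $G_d$ acting diagonally has index at most two, and the other elements exchange the two points of every plane. In particular, $G$ is a $2$-group.
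\item Suppose that some $u\in N^\vee\cap V$ has a zero coordinate and that its class is linked to $a_1$, $a_2$ and $a_3$. Then $G$ embeds in $2\times(2^3\wr2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The element $z_jz_k$ has trace $0$ on $V_i$ and negates no vector of $I_i$. So $\gen{z_j,z_k}$ acts freely on the eight pairs. Each of the two orbits gives a tetrad, with one point in each plane of $V_i$.

The space $V_i\cap V_j$ consists of two planes. Take a tetrad of $I_i$ and a tetrad of $I_j$, and let $x$ and $y$ be the products of their points in these two planes. All the numbers $\pm x\pm y$ equal $\pm\frac12$, so $\{|x|,|y|\}=\{0,\frac12\}$. Thus the bases of the planes agree, and the two tetrads share exactly one point. Consequently an element of $G$ either preserves all six tetrads or exchanges $T_i$ and $T_i'$ for every $i$.

(2) An element of $G_d$ preserves the frames, so it changes an even number of signs on each tetrad. These six conditions are independent and define a group of rank $8$. Its subgroup $\Delta$ of elements that are scalar on each plane has order $16$. All squares in $G$ lie in $\Delta$, and so does the centralizer in $G_d$ of any element outside $G_d$.

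By (a), the coordinates of $u$ are integers. Let $J$ be the set of points where they are odd. The hypothesis implies that
\begin{equation}\label{eq:odd}
|J\cap T_1|+|J\cap T_2|+|J\cap T_3|\quad\text{is odd}.
\end{equation}
The corresponding sum is even for each of the six tetrads. Apply (b) to $gu-u$. It shows that every $g\in G_d$ changes an even number of signs on $J$. By \eqref{eq:odd} this is a new condition, so $G_d$ has rank at most $7$. This finishes the case $G=G_d$.

Now let $s\in G\setminus G_d$. The sets of odd coordinates of integral vectors in $S_G\cap V$ form a code of length $14$ and minimum weight at least $8$. By the Griesmer bound its dimension is at most three, so it is spanned by the sets $T_i\cup T_i'$. It contains $J+sJ$. Adding vectors of the $I_i$ to $u$ preserves \eqref{eq:odd}, and in this way we can arrange that $J$ is a union of planes.

Apply (b) to $gu-u$ for $g\notin G_d$. It shows that $g^2$ is $-1$ on an even number of the planes of $J$. By \eqref{eq:odd}, $z_1z_2z_3$ is $-1$ on an odd number of them. So the Frattini subgroup $\Phi(G)=\gen{[G_d,s],s^2}$ is a proper subgroup of $\Delta$.

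We now have $|\Phi(G)|\leq8$ and $|C_{G_d}(s)|\leq16$. If $s^2\notin[G_d,s]$, enlarge the module $G_d$ by a generator $x$ with $[x,s]=s^2$. This changes neither bound. We may thus assume that $s^2=1$. Then $G\cong2^m\times(2^j\wr2)$ with $j\leq3$ and $m+j\leq4$, and this group embeds in $2\times(2^3\wr2)$.
\end{proof}

\subsection{Pentads}

In a pentad, two classes are fused exactly when they have the same group $E_a$. So fusion partitions the pentad, and we call the sizes of the parts its \emph{pattern}.

Suppose $a_1,a_2,a_3$ are fused, with involution $z$. Then the nonsingular class $a_4+a_5$ is represented in $V_z$, so $a_4$ and $a_5$ are fused. If four classes are fused, the fifth is represented in $V_z$ and is fused with them. The possible patterns are therefore
\[
(1,1,1,1,1),\quad(2,1,1,1),\quad(2,2,1),\quad(3,2),\quad(5).
\]

Let $2^6{:}3$ denote the extension of $\BF_4^3$ by the scalars.

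\begin{proposition}\label{prop:unbiased}
If some pentad has pattern $(1,1,1,1,1)$, then $G$ embeds in $2\times(2^3\wr2)$ or $2\times(2^6{:}3)$.
\end{proposition}

\begin{proof}
Choose a minimal normal subgroup $Z_i\leq E_i$ of $G$ for each $i$.

\emph{Case 1: $Z_1$ and $Z_2$ are not central.} By \eqref{eq:mult}, both have order four. For $P=Z_1\times Z_2$, the space $V_P$ is the sum of fifteen lines, one for each nontrivial character. We arrange the characters in the $4\times4$ grid $\hat Z_1\times\hat Z_2$. The group $G$ is faithful on $V_P$, so $C=C_G(P)$ is diagonal and elementary abelian. The group $Z_2$ acts freely on the pairs of $F_{a_1}$. Hence each nonzero row is a tetrad of $F_{a_1}$, and likewise each nonzero column is a tetrad of $F_{a_2}$. Elements of $C$ change an even number of signs on each of them.

Let $j\geq3$ and $1\neq z\in E_j$. Then $z\in C$, and we view its signs as a function to $\BF_2$. By \eqref{eq:unb}, it has weight two on each nonzero row and column. By Lemma \ref{lem:not3}, it has even weight on every $2\times2$ subgrid of the nonzero $3\times3$ grid. So it is the restriction of an affine function on $\hat P$, whose linear part lies in $P\setminus(Z_1\cup Z_2)$.

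Choose a $3$-element $g\in G$ acting nontrivially on both $Z_1$ and $Z_2$. Taking linear parts embeds $E_j$ equivariantly in $P$, so $g$ fixes no involution of $E_j$. The constant term is a $g$-invariant linear form on $E_j$, and therefore vanishes. Thus $E_j$ is a subgroup of order four in $P$.

The five groups $Z_1,Z_2,E_3,E_4,E_5$ are now the lines of an $\BF_4$-structure on $P$. As $G$ normalizes each of them, $G=C\rtimes\gen g$, where $g$ acts on $P$ as a scalar of order three. Applying the first paragraph to all five subgroups, we see that $C$ is even on each affine $\BF_4$-line of $\hat P$ that misses the origin.

A $g$-invariant sign function is constant on each of the five punctured lines through the origin. The parity conditions make it constant, so $|C^g|\leq2$. The part of $\BF_2^{15}$ moved by $g$ has dimension ten, and the rows and columns impose four independent conditions on it. So $|[C,g]|\leq2^6$, and $G$ embeds in $2\times(2^6{:}3)$.

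\emph{Case 2: at least four of the $Z_i$ are central.} Write $Z_i=\gen{z_i}$ for these indices.

Suppose first that $z_jz_k\in E_i$ for three distinct such indices. Replacing $z_i$ and relabelling, we may assume that $z_1z_2z_3=1$ and that $z_4$ is central. Then $V_1+V_2+V_3$ is a sum of three spaces of dimension four. By \eqref{eq:unb}, a vector of $I_4$ has a component of norm $\frac12$ in each of them. So $t(z_j,z_k,z_4)=2$ for distinct $j,k\leq3$.

For $j\leq3$ consider the condition $z_4\in z_kE_j$, which does not depend on the choice of $k\in\{1,2,3\}\setminus\{j\}$. It holds for at most one $j$, because for instance $z_3E_1\cap z_3E_2=\{z_3\}$. The other two indices and $4$ give a good triple. A vector of the remaining set $I_i$, $i\leq3$, serves as $u$ in Lemma \ref{lem:good}(2).

We may therefore assume that there is no such relation. Then no triple of the central $z_i$ has $t=0$, and every triple with $t=2$ is good. If four of them have product $1$, then three of these form a good triple, and the fourth supplies $u$. So we exclude this relation too.

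There is a triple with $t=2$. Otherwise four central $z_i$ have $t=4$ for all their triples, so their spaces $V_i$ share a space $W$ of dimension four. Let $z_5$ belong to the remaining class, and let $w\in I_5$ have a component of norm $x$ in $W$. Then $x+4(1-x)\leq2$, so $x\geq\frac23$. This gives $t(z_1,z_2,z_5)\geq\frac83$, and hence $W\subset V_5$ by Lemma \ref{lem:not3}. The five spaces $V_i$ would then span a space of dimension $24$.

So we may take $z_1,z_2,z_3$ to be good. Then $G$ is a $2$-group and all five $Z_i$ are central. If $z_4$ or $z_5$ lies outside $G_d$, then $G_d\leq\Delta$, and $G$ is elementary abelian of rank at most five. Assume that both lie in $G_d$. The space $V_4$ meets each $V_i$, $i\leq3$, in dimension four, and each $V_i\cap V_j$ in even dimension. Hence its intersections with the seven planes have dimensions of the same parity.

If these dimensions are all $1$, then $V_4$ is spanned by seven points and a line orthogonal to $V$. By (a), the components of the vectors of $I_4$ on this line have norms in $\frac12\BZ$. Summed over the eight pairs these norms give $2$. So some $u\in I_4$ lies in $V$, and Lemma \ref{lem:good}(2) applies. The same argument works for $z_5$.

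There remains the case $z_4,z_5\in\Delta$. Since $z_i$ and $z_iz_j$ have rank $8$, the five involutions give five distinct points of the Fano plane $\Delta/\{\pm1\}$. Five points of this plane form two intersecting lines. Hence either three of the $z_i$ or four of them have product $1$, and both cases were excluded.
\end{proof}

\begin{proposition}\label{prop:twofused}
If some pentad has pattern $(2,2,1)$ or $(3,2)$, then $G$ embeds in $2\times(2^3\wr2)$, $2\times M_{20}$ or $2^2\times\fS_4$, or else $G$ properly contains $2^3\times3$.
\end{proposition}

\begin{proof}
Let $B$ be the span of the pentad. Label it so that $a_1,a_2$ are fused, $a_4,a_5$ are fused, and $a_3$ is not fused with $a_4$. Let $z\neq z'$ be the two central involutions, and let $e\in a_1+a_2$ and $e'\in a_4+a_5$ have norm $1$. Write
\[
V_z=W_0\oplus W_1,\qquad V_{z'}=W_0\oplus W_2,\qquad V_{zz'}=W_1\oplus W_2,
\]
with $\dim W_i=4$. We have $z'e=e$, since otherwise $a_3$ would be represented in $V_{z'}$. So $e\in W_1$, and
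\[
G=\gen{z,z'}\times G_0,
\]
where $G_0$ is the stabilizer of $e$ and $e'$.

\emph{Case 1: for some singular $c\in B^\perp$, the class $b=a_1+c$ is represented in none of $V_z,V_{z'},V_{zz'}$.} Then $b$ is unbiased to $a_2$ and $a_4$, and it is linked to $a_5$ and to the class of $e$. Let $w\in F_b$ have components of norm $x_i$ in $W_i$. We have $x_0+x_1=x_0+x_2=1$ and $x_1>0$. By \eqref{eq:012}, $x_1+x_2=1$. Hence all $x_i$ equal $\frac12$, and $t(z,z',z_b)=2$ for each nontrivial $z_b\in E_b$.

Let $Z\leq E_b$ be a minimal normal subgroup of $G$. If $Z=\gen{z_b}$ is central, then $z,z',z_b$ is a good triple for $a_2,a_4,b$. Lemma \ref{lem:good}(2) applies with $u\in F_{a_5}$.

Otherwise \eqref{eq:mult} shows that $|Z|=4$ and that $P=\gen{z,z'}\times Z$ has fifteen distinct characters on $V_P$. The group $C=C_G(P)$ is elementary abelian, and $G/C\leq\GL(Z)$. Take $g\in G$ of order three. If $|C^g|\geq8$, then $G$ properly contains $2^3\times3$. So assume $C^g=\gen{z,z'}$.

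An element of $P\setminus\gen z$ has trace $0$ on $V_z$ and negates no vector of $F_{a_2}$. So $P$ is transitive on $F_{a_2}$, and every element of $C$ agrees on $V_z$ with an element of $P$. The same holds on $V_{z'}$. Since $Z$ is faithful on $W_0$, the group $[C,g]$ is the product of $Z$ and its kernel on $V_z+V_{z'}$. This kernel is $g$-stable. If nontrivial, it contains a four-group, whose coinvariant space has dimension at least $12$. But only $21-12=9$ dimensions are available. Hence $C=P$, and $G_0$ is $\fA_4$ or $\fS_4$.

\emph{Case 2: there is no such $c$.} The space $B^\perp$ has plus type, so it is spanned by singular classes. Thus $A$ is generated by the classes represented in $V_z$, $V_{z'}$ and $V_{zz'}$. We claim that $G/\gen z$ is superspecial. For $\sigma=2$ this is Lemma \ref{lem:descent} applied to $a_1$.

Let $\sigma\geq3$, and put $L_i=\frac12(N\cap W_i)$. By \eqref{eq:basic}, the representatives in these three spaces lie in $L_0\oplus L_1\oplus L_2$. Each $L_i$ is an eigenlattice of rank four of an involution of $\mathbf E_8(\frac12)$, so it has type $\mathbf D_4$ or $\mathbf A_1^4$. Accordingly $\bar L_i=L_i/(L_i\cap L_i^\vee)$ is an anisotropic plane or zero. Since $A$ is nondegenerate, we get $\sigma=3$ and $A\cong\bar L_0\oplus\bar L_1\oplus\bar L_2$.

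A class in $\bar L_0\oplus\bar L_1$ has a representative whose $W_2$-component lies in $L_2^\vee$. This lattice is the projection of $S_{z'}$, so the class is represented in $V_z$. Choose a totally singular plane $Y$ in the plus-type space $\bar L_0\oplus\bar L_1$. Each singular class of $Y$ is linked to a singular class of that space, and hence fused with it. So the frames of $Y$ lie in $V_z$. Only $\pm1$ acts trivially on the discriminant group of $\mathbf E_8(2)$. Lemma \ref{lem:descent} applied to $Y$ therefore proves the claim.

Thus $H=\gen{z'}\times G_0$ is superspecial and $G\cong2\times H$. If $G_0$ is a $2$-group, then $H$ embeds in $M_{20}$ by Lemma \ref{lem:groups}(1).

Suppose that $G_0$ is not a $2$-group. The projection of $F_{a_2}$ to $W_0$ consists of four orthogonal pairs, and each vector has two preimages. The same holds for $F_{a_4}$. So an element of odd order that is trivial on $W_0$ is trivial on $V_z+V_{z'}$, and hence trivial by Lemma \ref{lem:small}. A subgroup of odd order therefore permutes four pairs faithfully. So $|G_0|=3\cdot2^n$, and $G_0\leq\fS_4$ by Lemma \ref{lem:groups}(2).
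\end{proof}

\begin{proposition}\label{prop:onefused}
If $\sigma=2$ and the pentad has pattern $(2,1,1,1)$, then $G$ embeds in $2\times M_{20}$.
\end{proposition}

\begin{proof}
Let $a_1,a_2$ be fused, with involution $z$ and vector $e$. Then $G=\gen z\times H$, where $H$ is the stabilizer of $e$, and $H$ is superspecial by Lemma \ref{lem:descent}. If $z_3\in E_3$ negated $e$, the class $a_4+a_5=a_1+a_2+a_3$ would be represented in $V_{z_3}$. Then $a_4,a_5$ would be fused. Hence $E_3\leq H$, and likewise $E_4,E_5\leq H$. So $H$ has three distinct minimal normal $2$-subgroups. Either two of them are central or two are not, and Lemma \ref{lem:groups}(1) applies.
\end{proof}

\begin{proposition}\label{prop:allfused}
If every class of $A$ is represented in $V_z$ for a central involution $z$ of rank $8$, then $G$ embeds in $2\times\fS_5$.
\end{proposition}

\begin{proof}
Put $K=N^z$, so that $A_{S_z}=A\oplus A_K(-1)$. The space $A_K$ has minus type and dimension $8-2\sigma\leq4$. We show that $G$ is faithful on $V_z$.

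Let $g$ have prime order and act trivially on $V_z$. Then $S_g$ is a primitive sublattice of $K$ of rank $r\leq13$. The lattice $K$ has rank $14$ and is unimodular at $3$, so case (3) of Lemma \ref{lem:small} is impossible. In the other cases, $(K^\vee\cap V_g)/S_g$ is a subspace of $A_K$ of dimension at least $r-(14-r)$. Hence $r=8$ and this subspace has dimension at least two.

As $A_K$ has no totally singular plane, the subspace contains a nonsingular class. It is represented by a vector of norm $1$ in $K^\vee\cap V_g$. This vector glues with a vector of norm $1$ in $S_z^\vee$ to give a root of $S_G$, a contradiction.

So $G$ is a subgroup of $W(\mathbf E_8)$ fixing pointwise a four-dimensional minus-type subspace of $\mathbf E_8/2\mathbf E_8$. The full stabilizer is $\{\pm1\}\times W(\mathbf A_4)$.
\end{proof}

\begin{lemma}\label{lem:exhaust}
One of Propositions \ref{prop:unbiased}--\ref{prop:allfused} applies to $G$.
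\end{lemma}

\begin{proof}
This is clear for $\sigma=2$. Let $\sigma\geq3$, and suppose that all pentads have pattern $(2,1,1,1)$ or $(5)$.

Suppose one of them has pattern $(5)$, with span $B$ and involution $z$. For each singular $c\in B^\perp$, the pentad $a_1+c,a_2,a_3,a_4,a_5+c$ has three fused classes, so it has pattern $(5)$. Hence $c$ is represented in $V_z$, and Proposition \ref{prop:allfused} applies.

Otherwise the span of each pentad has exactly one class containing a vector of norm $1$ in $V_G$. A six-dimensional space of minus type contains $216$ such spans, and each of its nonsingular classes lies in $60$ of them. Since $60\nmid216$, this is impossible.
\end{proof}

\subsection{Proofs of the main results}\label{ss:end}

\begin{proof}[Proof of Proposition \ref{prop:refined}]
Part (2) was proved in Section \ref{sec:finite}. By the results of this section, an admissible group either properly contains $2^3\times3$ or embeds in one of
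\begin{gather*}
\Gamma_1,\quad\Gamma_2,\quad\Gamma_3',\quad2\times\fS_5,\quad2^2\times\fS_4,\\
2\times(2^3\wr2),\quad2\times(2^6{:}3),\quad2\times M_{20}.
\end{gather*}

The group $\Gamma_3$ acts symplectically on a K3 surface, by Appendix \ref{app}. This surface is supersingular by part (2), so $\Gamma_3$ is admissible. It does not contain $2^3\times3$, by Lemma \ref{lem:sub}, and its order is divisible by $2^{11}$. So it embeds in $\Gamma_3'$. The two groups have the same order, hence $\Gamma_3\cong\Gamma_3'$.

By Lemma \ref{lem:sub}, $\Gamma_3$ contains $2\times(2^3\wr2)$ and $2\times(2^6{:}3)$. To find $2\times M_{20}$, take a singular class of $A_\BW$ fixed by $\Gamma_3'$. The group $2^{1+8}_+$ is transitive on its $32$ vectors of norm $2$. The stabilizer $H$ of one of them in $\Gamma_3'$ is an extension of $\SL_2(4)$ by a submodule $2^4$ of $2^{1+8}_+/\{\pm1\}$. The description of $\Gamma_3$ shows that this submodule is the natural one. The extension splits \cite{Bel78}, so $H\cong M_{20}$. Hence $\{\pm1\}\times H$ is the required subgroup.

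Finally, none of the five groups in the left column of Theorem \ref{thm:main} contains $2^3\times3$. Applying what we have proved to $2^3\times3$ itself, we find that it is not admissible. Hence no admissible group contains it. Lemma \ref{lem:geometry} now gives part (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Necessity is Proposition \ref{prop:refined}. The groups $\Gamma_1$ and $\Gamma_2$ act on the surface of Artin invariant $1$ \cite[Theorem 1.2]{OS24}. The other nine are realized in Proposition \ref{prop:examples}.

It remains to exclude inclusions. The groups $\Gamma_i$ have no elements of order $14$ or $20$, and the centralizer of an element of order three in them has order not divisible by four. Each of the other eight groups violates one of these conditions. The $\Gamma_i$ do not embed in each other, by their orders and because $\Gamma_1$ has no element of order $10$.

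Among the other eight groups, only two contain $Q_8$, and neither of their orders divides the other. The two groups of order $144$ have different centres. Their subgroups of index two contain $\fA_4$, while $2\times\fS_3\times\fS_3$ does not. All remaining inclusions are excluded by the orders.
\end{proof}

\appendix

\section{Explicit Surfaces}\label{app}

Let $\omega\in k$ be a primitive cube root of unity, and let $e_i$ denote the elementary symmetric polynomials. Birational automorphisms of a K3 surface are regular, so any birational model may be used. Since $k$ has no root of unity of even order, a group generated by $2$-elements acts symplectically.

We first define $\Gamma_3$. Consider the surface
\begin{equation}\label{eq:big}
z^2+z=x^4y+xy^4 .
\end{equation}
For $a,b\in\BF_{16}$ and $c^2+c=a^4b+ab^4$, it has the automorphism
\[
t_{a,b}(x,y,z)=(x+a,\ y+b,\ z+b^8x^2+b^4x+a^8y^2+a^4y+c).
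\]
We take $c=0$ when $ab=0$. Let $\zeta$ be the involution $z\mapsto z+1$, and let $\operatorname{tr}$ be the trace from $\BF_{16}$ to $\BF_2$. Then
\[
[t_{a,b},t_{a',b'}]=\zeta^{\operatorname{tr}(ab'^4+a'b^4)}.
\]
So these maps form an extraspecial group $2^{1+8}_+$. It is normalized by $\SL_2(4)\cong\fA_5$, acting linearly on $(x,y)$. We let $\Gamma_3$ be the semidirect product. Extraspecial groups of this kind are familiar from the curves of van der Geer--van der Vlugt \cite{GV92}. The Barnes--Wall lattice occurs on related elliptic surfaces in work of Elkies \cite{Elk94}.

\begin{lemma}\label{lem:sub}
The group $\Gamma_3$ contains $2\times(2^6{:}3)$, $2\times(2^3\wr2)$ and $4{:}4$. The centralizer of an element of order three has order six.
\end{lemma}

\begin{proof}
For $\beta\in\BF_4$, let $s_\beta$ be the shear $x\mapsto x+\beta y$. The $t_{a,0}$ and the $s_\beta$ generate an elementary abelian group of order $2^6$, and adjoining $\zeta$ gives one of order $2^7$. The matrix $\operatorname{diag}(\omega,\omega^2)$ acts without fixed points on the first group and on $\BF_{16}^2$. This gives the first subgroup and the last assertion.

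The involution $t_{0,1}$ normalizes the group of order $2^7$, with commutator subgroup of order eight. This gives the second subgroup.

Put $f=s_1t_{0,1}$ and $g=s_\omega t_{0,\omega^2}$. Modulo $\zeta$, the elements $f^2$, $g^2$ and $[f,g]$ all equal $t_{1,0}$. Replacing $f$ by $ft_{a,0}$ multiplies $f^2$ by $\zeta^{\operatorname{tr}(a)}$ and $[f,g]$ by $\zeta^{\operatorname{tr}(\omega^2a)}$. So we can arrange that $[f,g]=f^2=g^2\zeta$. Then $\gen{f,g}\cong4{:}4$.
\end{proof}

\begin{proposition}\label{prop:examples}
Each group of Theorem \ref{thm:main} other than $\Gamma_1$ and $\Gamma_2$ acts faithfully and symplectically on a K3 surface over $k$.
\end{proposition}

\begin{proof}
All nine groups except $2\times F_{21}$ are generated by $2$-elements.

\emph{$\Gamma_3$.} The closure of \eqref{eq:big} is the double plane $z^2+w^3z=w(x^4y+xy^4)$. Its only singularities are five nodes on $w=0$, so its resolution is a K3 surface.

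\emph{$2\times\fS_5$.} Take the Hessian quartic $e_1=e_4=0$ in $\BP^4$. Its only singularities are nodes at the ten points with three zero coordinates. The group is generated by the permutations and by $x_i\mapsto1/x_i$.

\emph{$2^2\times\fS_4$.} Take the quartic
\[
s^4+s=(u^2+u)^2+(u^2+u)(v^2+v)+(v^2+v)^2 .
\]
The group $\BF_4$ translates $s$, and the affine group of $\BF_2^2$ acts on $(u,v)$. With $q=s^2+u^2+uv+v^2$, the homogeneous equation is
\[
q^2+wuv(u+v)+w^2(u^2+uv+v^2)+w^3s=0.
\]
It is singular only at the three points $w=q=uv(u+v)=0$. The quadratic part at each is $q^2+qw+w^2$, so they are rational double points of type $A$.

\emph{$Q_8\times\fS_3$ and $Q_8\times D_{10}$.} For $n=3$ and $n=5$, take
\[
y^2+y=x^3+t^n+t^{-n}.
\]
Its Weierstrass model $y^2+t^3y=x^3+t^{6+n}+t^{6-n}$ has discriminant of order $12$ at $0$ and at $\infty$. The model is minimal there, since the quadratic twist is ramified. So the surface is K3. The group $Q_8$ acts on $(x,y)$ by automorphisms of the curve $y^2+y=x^3$, and $D_{2n}$ acts on $t$.

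\emph{$2\times F_{21}$.} Take the double plane
\[
w^2+xyzw=x^5y+y^5z+z^5x .
\]
At a singular point $xyz=0$, say $z=0$, and the other partial derivatives force $x=y=0$. So the surface is smooth. The covering involution commutes with the cyclic permutation and with $\operatorname{diag}(\xi,\xi^2,\xi^4)$, where $\xi$ has order seven. The last two maps preserve the equation and have determinant one, so they are symplectic.

\emph{$2\times\fS_3\times\fS_3$.} Over the torus $xyz=1$, take
\[
w^2+w=\frac xy+\frac yx+\frac yz+\frac zy+\frac zx+\frac xz .
\]
It extends to a double cover $w^2+sw=f$ of the toric del Pezzo surface of degree six. Here $s\in H^0(-K)$ cuts out the boundary and $f\in H^0(-2K)$. On each boundary curve $f$ has only simple zeros, at the two corners, and $df$ is nowhere zero along the curve. So the cover is a smooth K3 surface. One factor $\fS_3$ permutes $x,y,z$. The other is generated by multiplication by $\omega$ and by inversion.

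\emph{$2\times\fA_{4,3}$.} In $\BP^5$, take the three quadrics
\[
y_i^2+x_iy_i=x_jx_k\qquad(\{i,j,k\}=\{1,2,3\}).
\]
A relation among their gradients can involve only indices with $x_i=0$. There are at most two such indices, and the corresponding gradients are independent. So the surface is a smooth K3 surface. The maps $y_i\mapsto y_i+x_i$, the permutations, and $\operatorname{diag}(1,\omega,\omega^2)$ acting on both $x$ and $y$ generate $2^3{:}\fA_{3,3}\cong2\times\fA_{4,3}$.

\emph{$\fS_3\times\fS_4$.} Let $Y\subset\BP^4$ be given by
\[
e_2(x_1,x_2,x_3)=st,\qquad e_3(x_1,x_2,x_3)=s^3+t^3 .
\]
At a singular point we have $x_jx_k=\lambda(x_j+x_k)$ for all $j\neq k$, together with $s^2=\lambda t$ and $t^2=\lambda s$. Summing the first three equations gives $st=0$, and then $s=t=0$. This leaves the three coordinate points of the $x$-plane. At $x_1=1$ the local equation is
\[
x_2^2+(st+s^3+t^3)x_2+s^3+t^3=0,
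\]
a rational double point of type $D_4^1$. So the resolution of $Y$ is a K3 surface, and $b_2(Y)=10$.

Let $X$ be the normalization of $Y$ in the extension
\[
a_i^2+a_i=(x_j+x_k)\,s/t^2,\qquad a_1+a_2+a_3=0 .
\]
The functions $r_i=1+x_jx_k/e_2$ have sum zero and satisfy
\[
r_i^2+r_i=(x_j+x_k)(s/t^2+t/s^2).
\]
Hence $X\to Y$ is \'etale where $t\neq0$ and where $s\neq0$, that is, outside the three singular points. On the conic $s=t$, $x_2=0$, the equation for $a_3$ has a simple pole at the first singular point. By symmetry, $X$ is irreducible of degree four over $Y$, and the cover is locally nontrivial at each singular point. The singularity $D_4^1$ has local fundamental group $\BZ/2$ and a smooth universal cover \cite{Art77}. So $X$ is smooth with trivial canonical bundle, and it has two points over each singular point of $Y$.

The deck transformations and the permutations of the indices generate $\fS_4$. This group commutes with the group $\fS_3$ generated by
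\[
\tau\colon(s,t)\mapsto(\omega s,\omega^2t)
\quad\text{and}\quad
(s,t,a_i)\mapsto(t,s,a_i+r_i).
\]
The map $\tau$ has three fixed points on $Y$ and six on $X$. As $\tau$ is tame, these numbers are its traces on the cohomology of $Y$ and of $X$ \cite[Theorem 3.2]{DL76}. So the inclusion $H^*(Y,\BQ_\ell)\subset H^*(X,\BQ_\ell)$ is strict. A surface with trivial canonical bundle and $b_2\geq10$ is a K3 surface or an Enriques surface, and in the second case the inclusion would be an equality. Hence $X$ is a K3 surface.
\end{proof}

\end{document}
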